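\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\title{Broken rays and the minimal loss caused by trapping in obstacle scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In scattering by a smooth potential, a trapped trajectory makes the cutoff
resolvent at frequency $\lambda$ exceed the nontrapping bound by a factor of at
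least $c\log\lambda$. We show that this is false for obstacles. In each dimension
$n\geq3$ we construct a smooth obstacle with a periodic ray for which the factor
has the exact order $\log\log\lambda$. We also prove that $\log\log\lambda$ is a
lower bound for every smooth obstacle that has a periodic ray with tangencies of
finite order, or a trapped ray whose limiting tangencies are all diffractive.
Both proofs use high frequency solutions concentrated along broken rays.
\end{abstract}

\section{Introduction.}

Let $\cO\subset\R^n$ be a compact obstacle with $C^\infty$ boundary and connected
exterior $\Omega$. Consider the Schr\"odinger equation
\begin{equation}\label{1.1}
i\frac{\partial u}{\partial t}+\Delta u=0\ \ \mbox{in}\ \ \Omega\times\R,
\qquad u|_{\partial\Omega\times\R}=0,
\end{equation}
and the outgoing Dirichlet resolvent $R(\lambda)=(-\Delta-(\lambda+i0)^2)^{-1}$.
Fix $\chi\in C_0^\infty(\R^n)$ equal to $1$ near a closed ball containing $\cO$.
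We call
\begin{equation}\label{1.2}
\cL(\lambda)=\sup_{\lambda\leq\mu\leq2\lambda}\mu\,\|\chi R(\mu)\chi\|_{L^2\to L^2}
\end{equation}
the loss at frequency $\lambda$. By Kato's theorem [K], a solution of (\ref{1.1})
with spectrum in $\lambda\leq\sqrt{-\Delta}\leq2\lambda$ satisfies
\begin{equation}\label{1.3}
\int_{-\infty}^\infty\|\chi u(t)\|^2dt\leq C\lambda^{-1}\cL(\lambda)\|u(0)\|^2 .
\end{equation}
Thus $\cL(\lambda)$ limits the distance that a wave packet can travel without
leaving the vicinity of the obstacle.

If all generalized rays escape, then $\cL$ is bounded (Vainberg [Va], Melrose and
Sj\"ostrand [MS]). Ralston [R] showed that trapping destroys uniform local energy
decay, and Burq [B2] showed that it destroys the estimate (\ref{1.3}) with bounded
$\cL$. The largest possible loss is exponential [B1], and polynomial bounds hold
for parabolic trapping [CSGS]. The smallest loss known for a smooth trapping
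obstacle is $\log\lambda$. It occurs outside several convex bodies, see Ikawa [I],
Burq [B2] and Vacossin [V].

Bony, Burq and Ramond [BBR] proved that for semiclassical Schr\"odinger operators
with smooth potentials the loss at a trapping energy is always at least
logarithmic. They follow a coherent state up to the Ehrenfest time, and for this
the classical flow has to be Lipschitz. The billiard flow is not Lipschitz at rays
tangent to the boundary. To our knowledge it has remained open whether their
theorem holds for smooth obstacles, and no lower bound with a rate was known when
the trapped rays are tangent. (For polygons, a ray trapped only through
diffraction at corners may cause no loss at all [BW].) The purpose of this paper
is to show that the theorem fails for smooth obstacles and to find the rate that
replaces $\log\lambda$.

Related constructions appear in Eskin's proof of the Aharonov-Bohm effect [E]. He constructs
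solutions of the Schr\"odinger equation with a large frequency $k$ that follow a
transversally reflected broken ray during a time $T'/k$, with $T'$ fixed. In
Remark 3.1 of [E] he arranges mirrors so that a beam is split and its two parts are
brought together again. We reflect geometric optics solutions at our mirrors as he
does, and our obstacle resembles his arrangement.

The paper is organized as follows. In \S2 we recall the properties of generalized
rays. In \S3 we construct solutions that follow a ray through reflections,
tangencies and gliding arcs, with $T'$ as large as $c\log\log k$. This gives the
following theorem.

\begin{theorem}\label{th1}
Let $n\geq2$. Suppose that $\Omega$ contains a generalized ray, bounded for
$t\geq0$, of one of the following two kinds:

(a) the ray is periodic and all its tangencies with $\partial\Omega$ have finite
order;

(b) all tangencies in the closure of the ray in phase space are diffractive.

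\noindent Then $\cL(\lambda)\geq c\log\log\lambda$ for large $\lambda$, where $c>0$.
\end{theorem}

In \S4 we build an obstacle out of two mirrors and a cylinder. The cylinder
touches the ray joining the mirrors and splits a beam along this ray into a direct
half and a reflected half. One of the mirrors exchanges the two halves, so that on
the way back the cylinder deflects the half that it missed, as in Foucault's
knife-edge test. A deviation $\e$ from the ray grows to $\sqrt\e$ in one round
trip. We prove that waves escape as fast as this suggests.

\begin{theorem}\label{th2}
For every $n\geq3$ there is a $C^\infty$ obstacle in $\R^n$, diffeomorphic to a
ball, which has a periodic ray and satisfies
\begin{equation}\label{1.4}
c\log\log\lambda\leq\cL(\lambda)\leq C\log\log\lambda
\end{equation}
for large $\lambda$. The periodic ray is of both kinds (a) and (b).
\end{theorem}

Hence the logarithmic lower bound is false for obstacles, and Theorem \ref{th1} is
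sharp when $n\geq3$. The cases that we do not treat are listed in Remark 4.2.

Several tools are borrowed. The passage from a long-lived wave packet to a
resolvent bound is as in [BBR]. The functional in \S3.1 is a modulated energy in
the sense of Brenier [Br] and Lin and Zhang [LZ], combined with the energy used for
impact problems in [Sc]. The sign condition (\ref{4.2}) is of the Morawetz type
used in [CSGS]. The reduction to a return operator is in the spirit of [NSZ].

\section{Generalized rays}

Let $\nu$ be the unit normal pointing into $\Omega$. Fix a small $d_0>0$ and a
smooth function $d$ on $\overline\Omega$ that equals the distance to
$\partial\Omega$ where this distance is at most $2d_0$, is at least $2d_0$
elsewhere, and is constant outside a compact set.

By a ray we mean the projection $x(t)$ of a generalized bicharacteristic of the
wave equation, with direction $\xi=\dot x$, $|\xi|=1$. A tangency is diffractive if
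$d''(x)(\xi,\xi)>0$. We use the following facts from [MS] and [H, \S24.3].

(i) At isolated times the ray is reflected, and $\xi$ jumps by a positive multiple
of $\nu$. At all other times $\dot\xi=g\nu$, where $g\geq0$, and $g=0$ in $\Omega$.
Consequently, if $F$ is smooth and $\nu\cdot\nabla F\geq0$ wherever the ray changes
direction, then in the sense of distributions
\begin{equation}\label{2.1}
\frac{d^2}{dt^2}F(x(t))\geq F''(\xi,\xi).
\end{equation}

(ii) A sequence of rays in a bounded set has a subsequence that converges locally
uniformly to a ray. The directions converge at interior points.

(iii) On a compact time interval, a ray whose tangencies have finite order is
determined by any of its points in phase space. It consists of finitely many
straight segments and gliding arcs, and on the gliding arcs $g$ has only zeros of
finite order.

We also use the theorem of Melrose and Sj\"ostrand [MS], [H, Theorem 24.5.3] in its
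semiclassical form (see [Le] for the passage to this form). For a polynomially
bounded family of solutions of the Dirichlet wave equation with frequency of order
$1/h$, the boundary wave front set is a union of maximally extended generalized
bicharacteristics. This applies in particular to $e^{-it/h}v$ if
$(h^2\Delta+1)v=0$. For the semiclassical calculus see [Z].

We call a ray {\it tame} if it is bounded for $t\geq0$ and there are constants
$c,C,k>0$ and times $t_0<t_1<\dots$, with $c\leq t_{j+1}-t_j\leq C$, such that each
interval $(t_j,t_{j+1})$ has one of the following types.

\smallskip
(R) The ray is straight, and $d(x(t))$ is nondecreasing and at most $d_0$.

(A) The ray is straight and $d(x(t))\geq c(t_{j+1}-t)^k$. At $t_{j+1}$ either it is
reflected, or $d\leq d_0$ and $\xi\cdot\nabla d=0$.

(G) The ray glides, and either $\dot g\geq0$ throughout or $\dot g\leq Cg$
throughout.

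\smallskip\noindent
We also require that every reflection is preceded by an interval of type (A) and
followed by one of type (R).

\begin{lemma}\label{l21}
The rays in Theorem \ref{th1} are tame.
\end{lemma}

{\bf Proof.} In case (a) apply (iii) to one period. A straight segment between
consecutive contacts with $\partial\Omega$ splits into a short interval of type (R)
and an interval of type (A). On a gliding arc $\dot g\geq0$ just after a zero of
$g$, $\dot g\leq0$ just before it, and $g\geq c$ elsewhere.

In case (b) put $y(t)=d(x(t))$. By compactness there is a small $c_0>0$ such that
$\ddot y\geq c_0$ whenever $y\leq c_0$ and $|\dot y|\leq c_0$. Let $t_*$ be a local
minimum of $y$ with $y(t_*)\leq c_0/2$; every reflection is such a minimum. Then
$\pm\dot y(t_*\pm s)\geq c_0s$ for $0<s\leq c_0/2$. So these minima are uniformly
separated. The gaps between them are bounded, since in a gap the ray is straight.
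Each gap splits into an interval of type (R) and one of type (A) with $k=2$. \qed

\section{The proof of the lower bound}

Let the ray be tame, let $H=-\frac12h^2\Delta$, $D=-i\nabla$, and let
$ih\,\partial_tu=Hu$ with the Dirichlet condition. We take
$$
u(x,t_0)=h^{-n/4}a_0\Big(\frac{x-y_0}{\sqrt h}\Big)e^{ix\cdot\xi(t_0+0)/h},
\qquad a_0\in C_0^\infty,\quad\|a_0\|=1,
$$
where $|y_0-x(t_0)|\leq C\sqrt h$ and the support lies in $\Omega$. For all $t$ we
have $\|(2H-1)u\|\leq C\sqrt h$, and $\|(hD)^\alpha u\|\leq C$ for $|\alpha|\leq2$
by elliptic regularity.

Write $\la F\ra=\int F|u|^2dx$. For real functions $F$ and vector fields $X$ that
are bounded with their derivatives, integration by parts gives
\begin{align}
&\frac d{dt}\la F\ra=\la\partial_tF\ra+\re\int\nabla F\cdot hDu\,\bar u,\label{3.1}\\
&\frac d{dt}\re\int X\cdot hDu\,\bar u=\re\int\partial_tX\cdot hDu\,\bar u
+\re\int\sum\partial_iX_j\,hD_iu\,\overline{hD_ju}\label{3.2}\\
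&\hspace{4.2cm}+\frac{h^2}2\int_{\partial\Omega}X\cdot\nu\,|\partial_\nu u|^2+O(h),
\nonumber\\
&\int F|hDu|^2=\la F\ra+O\big(\sqrt h\,\|F\|_\infty+h\|\nabla F\|_\infty\big).
\label{3.3}
\end{align}
Let $w(y)$ be comparable to $\min(|y|,1)$, with $w^2$ smooth and constant for large
$|y|$. Unless stated otherwise $w$ stands for $w(x-x(t))$. We measure the deviation
of $u$ from the ray by
$$
\delta(t)=\|wu\|+\|(hD-\xi(t))u\|+\sqrt h .
$$
Then $\delta(t_0)\leq C\sqrt h$. We shall show that each interval
$(t_j,t_{j+1})$ replaces a small $\delta$ by at most $C\delta^\alpha$, where $C$ and
$\alpha\in(0,1)$ do not depend on $j$ and $h$. Below $\psi$ is a cutoff equal to $1$
near $\{d\leq d_0\}$ and supported in $\{d<2d_0\}$.

\subsection{The case of a receding or gliding ray}

Let $v(x,t)$ be a smooth vector field with $v(x(t),t)=\xi(t)$, and let $a(t)\geq0$.
Put
$$
Z=(hD-v)u,\qquad \cE=\tfrac12\|Z\|^2+a\la d\ra+\la w^2\ra .
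$$
Since $|v-\xi|\leq Cw$, we have $\delta^2\leq C(\cE+h)$, and (\ref{3.1}) gives
$|\frac d{dt}\la w^2\ra|\leq C\cE$. Expand $\|Z\|^2$ and use (\ref{3.1}),
(\ref{3.2}) and the conservation of $\|hDu\|$. We get
\begin{multline}\label{3.4}
\dot\cE\leq C\cE+Ch-\re\int(\partial_tv+v\cdot\nabla v)\cdot Z\,\bar u
-\frac{h^2}2\int_{\partial\Omega}v\cdot\nu\,|\partial_\nu u|^2\\
+\dot a\la d\ra+a\re\int\nabla d\cdot hDu\,\bar u .
\end{multline}
Note that $\partial_tv+v\cdot\nabla v$ equals $\dot\xi(t)$ at the point $x(t)$.

On an interval of type (R) take $a=0$ and
$$
v=\psi\,\big(\xi-(\xi\cdot\nabla d-\dot y)\nabla d\big),\qquad y(t)=d(x(t)).
$$
Then $v\cdot\nu=\dot y\geq0$ on $\partial\Omega$, and
$\partial_tv+v\cdot\nabla v=O(w)$. Hence $\dot\cE\leq C\cE+Ch$, and $\delta$ grows
at most by a constant factor.

On an interval of type (G) take $v=\psi\,(\xi-(\xi\cdot\nabla d)\nabla d)$ and
$a=g+\gamma$, where $\gamma=\delta(t_j)^{1/2}$. Now $v\cdot\nabla d=0$ and
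$\partial_tv+v\cdot\nabla v=g\nabla d+O(w)$. In (\ref{3.4}) the boundary term
vanishes and the terms containing $g\nabla d$ cancel. Therefore
$$
\dot\cE\leq\Big(C+\frac{\max(\dot g,0)}{g+\gamma}\Big)\cE+C(\gamma^2+h).
$$
By (G), the exponential of the integral of the first bracket is at most
$C/\gamma$. Also $\cE(t_j)\leq C\delta(t_j)=C\gamma^2$. So $\cE\leq C\gamma$, and
$\delta(t)\leq C\delta(t_j)^{1/4}$ on the whole interval.

\subsection{The case of an approaching ray}

Consider an interval of type (A). Put $\delta_0=\delta(t_j)$, $t_*=t_{j+1}$ and
$\tau=\delta_0^{1/(2k+8)}$. Up to the time $t_*-\tau$ the ray stays at a distance
at least $2r$ from $\partial\Omega$, where $r=c'\tau^k$.

Let $\chi_t(x)=\chi_0((x-x(t))/r)$, where $\chi_0$ is supported in the unit ball and
equals $1$ near $0$. Let $v$ solve the free equation in $\R^n$ with
$v(t_j)=\chi_{t_j}u(t_j)$. Then
$\|(x-x(t))v\|+\|(hD-\xi)v\|\leq C(\delta_0+h/r)$, and
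$$
(ih\partial_t-H)(\chi_tv)=ih\nabla\chi_t\cdot(hD-\xi)v+\tfrac12h^2(\Delta\chi_t)v .
$$
Duhamel's formula gives $\|u-\chi_tv\|\leq C\delta_0/r^2$. It follows that $\|wu\|$
and $\int hDu\,\bar u-\xi$ are $O(\delta_0/r^2)$. Since
$\|(hD-\xi)u\|^2=2-2\xi\cdot\int hDu\,\bar u+O(\sqrt h)$, we obtain, for small
$\delta_0$,
\begin{equation}\label{3.5}
\delta(t)\leq C\sqrt{\delta_0}/r\leq\tau^2\ \ \mbox{for}\ \ t_j\leq t\leq t_*-\tau,
\qquad h^{1/4}\leq\tau^2 .
\end{equation}

Now let $|t-t_*|\leq\tau$. Put $x_*=x(t_*)$, $\nu_*=\nabla d(x_*)$,
$N=\nu_*\cdot hD$, and write the incoming direction as $\xi_T-\sigma\nu_*$ with
$\xi_T\perp\nu_*$. Here $\sigma>0$ if the ray is reflected and $\sigma=0$
otherwise. By (\ref{3.1}) and (\ref{3.3}),
\begin{equation}\label{3.6}
\|w(x-x_*)u\|+\|w(x-x_*)hDu\|\leq C\tau .
\end{equation}
For a unit vector $e\perp\nu_*$ the field $X=\psi\,(e-(e\cdot\nabla d)\nabla d)$ is
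tangent to $\partial\Omega$. So $(X\cdot hD-e\cdot\xi_T)u$ satisfies the Dirichlet
condition and solves the Schr\"odinger equation up to $O(h)$ in $L^2$. Its norm is
$O(\tau)$ at the time $t_*-\tau$, and therefore for $|t-t_*|\leq\tau$. By
(\ref{3.6}),
\begin{equation}\label{3.7}
\|e\cdot(hD-\xi_T)u\|\leq C\tau .
\end{equation}
Subtracting these components from (\ref{3.3}) we get
\begin{equation}\label{3.8}
\int F|Nu|^2=\sigma^2\la F\ra+O\big(\tau\|F\|_\infty+h\|\nabla F\|_\infty\big).
\end{equation}
If $\sigma\leq\tau$, then (\ref{3.6})--(\ref{3.8}) give
$\delta(t)\leq C\tau^{1/2}$ for $|t-t_*|\leq\tau$.

Let $\sigma>\tau$, so that $x_*\in\partial\Omega$, and put $f=\la d^2\ra$. Apply
(\ref{3.1}), and then (\ref{3.2}) with $X=d\nabla d$, which vanishes on
$\partial\Omega$. By (\ref{3.6}) and (\ref{3.8}), $\ddot f=2\sigma^2+O(\tau)$. At
the time $t_*-\tau$ we have $f=\sigma^2\tau^2+O(\tau^3)$ and
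$\dot f=-2\sigma^2\tau+O(\tau^2)$, by (\ref{3.5}). Put $y=d/\tau$ and integrate. At
the time $t_*+\tau$ each of the three quantities
$$
\la y^2\ra,\qquad\re\int yNu\,\bar u,\qquad\|Nu\|^2
$$
equals $\sigma^2+O(\tau)$. Hence $\|(N-y)u\|\leq C\tau^{1/2}$. Use this in
(\ref{3.8}) with $F=(y-\sigma)/(y+\sigma)$, for which $|F|\leq1$ and
$|\nabla F|\leq C\tau^{-2}$. We get
$$
\la(y-\sigma)^2\ra=\la F\,(y^2-\sigma^2)\ra=O(\tau^{1/2}).
$$
Thus $\|(N-\sigma)u\|\leq C\tau^{1/4}$. The outgoing direction is
$\xi_T+\sigma\nu_*$, so $\delta(t_*+\tau)\leq C\tau^{1/4}$. After a reflection we
start the next interval, which has type (R), at the time $t_*+\tau$.

\smallskip
{\bf Proof of Theorem \ref{th1}.} By Lemma \ref{l21} and the estimates above, the
quantity $\|wu\|$ is at most $Ch^{\alpha^j/2}$ on the first $j$ intervals, as long
as this bound is small. After its first contact with $\cO$ the ray stays in the
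ball near which $\chi=1$. Hence $\|\chi u(t)\|\geq\frac12$ on a time interval of
length $c\log\log(1/h)$.

Take $h=2/(3\lambda)$. The spectral projection of $u$ to
$\lambda\leq\sqrt{-\Delta}\leq2\lambda$ differs from $u$ by $O(\sqrt h)$. Apply
(\ref{1.3}) to this projection, noting that the time in (\ref{1.1}) is $h/2$ times
the present one. We get $\cL(\lambda)\geq c\log\log\lambda$. \qed

\section{The proof of the upper bound}

\subsection{The obstacle}

Let $n\geq3$. Write $x=(x_1,x_2,z)=(x',x_n)$ with $z\in\R^{n-2}$, and put
$x_1=r\sin\theta$, $x_2+1=r\cos\theta$. Let $a_\pm=\pm2e_1$ and $a_0=0$. The segment
$I=[a_-,a_+]$ touches the cylinder $r=1$ at $a_0$. The plane curve
\begin{equation}\label{4.1}
s\mapsto(\sin s,\cos s-1)+(2-s)(\cos s,-\sin s),\qquad|s|\ \mbox{small},
\end{equation}
is an involute of the circle $r=1$. It passes through $a_+$ and is orthogonal to
the tangent lines of the circle.

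Choose $G\in C^\infty(\R^{n-1})$ as follows. Near $a_-$, $G=x_1+2$. Near $a_0$,
$G=r-1$. Near $a_+$, $G$ depends only on $(x_1,x_2)$ and is a defining function of
(\ref{4.1}) with $\nabla G(a_+)=-e_1$. On the rest of $I$, $G>0$. For $|x'|\geq3$,
$G=|x'|^2$. Fix $c_1>3$ with $c_1^2>\max_{|x'|\leq3}G$.

Let $\delta>0$ now denote a small constant. Choose smooth functions $b,b_-$ of $x'$
with values in $[0,1]$. The function $b$ is supported within $2\delta$ of $a_0$ and
$a_+$, and equals $1$ exactly on the closed $\delta$-balls around these points. The
function $b_-$ is radial about $a_-$, is supported within $2\delta$ of it, and
equals $1$ only at $a_-$. Choose $g,g_-\in C_0^\infty(-1,1)$ vanishing at $0$, with
$g'\leq1$ and $g_-'\leq1$, such that $g'=1$ exactly on $[-\delta,\delta]$ and
$g_-'=1$ only at $0$. Define
$$
s(x)=x_n-b(x')g(x_n)-b_-(x')g_-(x_n),
$$
$$
\Phi=G(x')+(s(x)+c_1)^2-c_1^2,\qquad\cO=\{\Phi\leq0\}.
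$$

We have $\partial_ns\geq0$, with equality only at $a_-$ and on the two sets
$\{|x'-a|\leq\delta,\ |x_n|\leq\delta\}$, $a=a_0,a_+$. At these points $s=0$ and
$\nabla\Phi=\nabla G\neq0$. On $x_n=-c_1$ the zero set of $\Phi$ is the sphere
$|x'|=c_1$, and there $\nabla\Phi\neq0$. So $\partial\cO$ is smooth. It stays smooth
if we first scale $b,b_-$ to zero and then deform $G$ linearly to $|x'|^2$. Hence
$\cO$ is isotopic to a ball. Moreover
\begin{equation}\label{4.2}
(x_n+c_1)\nu_n\geq0\ \ \mbox{on}\ \ \partial\cO .
\end{equation}
Apart from the sphere just mentioned, $\nu_n$ vanishes only on three pieces: the
point $E_-=\{a_-\}$, a piece $E_0$ of the cylinder $r=1$ around $a_0$, and a piece
$E_+$ of the cylinder over (\ref{4.1}) around $a_+$. Near $a_-$ the boundary is
symmetric in $x_2$ and has the form $x_1+2=O(|x-a_-|^3)$.

Let $\gamma$ be the periodic ray that runs back and forth along $I$. It is reflected
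normally at $a_\pm$ and has a diffractive tangency at $a_0$.

We describe an oriented line close to $I$ by $(\theta,z;m,\zeta)$. Here $\theta,z$
are the coordinates of its point closest to the axis $r=0$, $m$ is the angular
momentum conjugate to $\theta$, and $\zeta=\xi_z$. Put
$$
p=|m|(1-|\zeta|^2)^{-1/2}-1,\qquad q=\theta\,\mbox{sign}\,m .
$$
Then $1+p$ is the distance from the line to the axis. The lines in the hyperplane
$x_2=0$ are those with $p=q=0$.

The points $a_-,a_0,a_+,a_0,a_-$ divide $\gamma$ into four legs, numbered $1$ to $4$
and then periodically. Their lines are $\sigma_1=\sigma_2=(0,0;1,0)$ and
$\sigma_3=\sigma_4=(0,0;-1,0)$. Let $\kappa_j$ take a line near $\sigma_j$ to the
next line of the same ray, which is near $\sigma_{j+1}$. The maps $\kappa_j$ are
local homeomorphisms, and $\kappa_2,\kappa_4$ are smooth canonical maps.

At the cylinder, that is for $j=1,3$,
\begin{equation}\label{4.3}
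p\circ\kappa_j=p,\qquad q\circ\kappa_j=q-k(p),
\end{equation}
where $k(p)=2\arccos(1+p)$ for $p<0$ and $k(p)=0$ for $p\geq0$.

Suppose that the plane projection of a line meets (\ref{4.1}) at the angle $\alpha$
to the normal. Before and after the reflection it has
$p=\cos\alpha-1\pm(2-s)\sin\alpha$, with opposite signs. If $\alpha=0$ it returns
along itself. Therefore
\begin{equation}\label{4.4}
p\circ\kappa_2=-ep,\qquad q\circ\kappa_2=-q+O(p),
\end{equation}
where $e$ is smooth and $e=1$ on $p=0$.

By the symmetry in $x_2$, the map $\kappa_4$ preserves $\{p=q=0\}$. Its differential
at $\sigma_4$ is that of the flat mirror $x_1=-2$, which gives
$|\partial(p\circ\kappa_4)/\partial q|=4$. Hence, near $\sigma_4$,
\begin{equation}\label{4.5}
\{p,p\circ\kappa_4\}\neq0,
\end{equation}
and $q$ and $q\circ\kappa_4$ are linear combinations of $p$ and $p\circ\kappa_4$
with smooth coefficients.

\begin{lemma}\label{l41}
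If $\delta$ is small, $\gamma$ is the only ray that is bounded for all $t\in\R$.
\end{lemma}

{\bf Proof.} Take such a ray. By (\ref{2.1}) and (\ref{4.2}) the bounded function
$(x_n(t)+c_1)^2$ is convex, so $x_n$ is constant. If $x_n=-c_1$, then (\ref{2.1})
with $F=|x'|^2$ contradicts boundedness. Otherwise the direction can change only on
$E_-\cup E_0\cup E_+$. There $\nu$ has no $z$-component, so $z$ is constant.

Suppose the direction changes on only one piece, around the point $a$. Then
$x(t)\cdot\nu(a)$ is convex and bounded, hence constant. So the ray is a straight
line, which is impossible. Thus the ray has a segment joining two different pieces,
and the direction of any such segment is $\pm e_1+O(\delta)$.

Follow the ray from there. At $E_0$ it is deflected at most once, by $O(\delta)$,
and must go on to the mirror in front of it. At $E_\pm$ it is reflected once and
must go on to another piece. So the ray makes a loop from $a_-$ to $E_+$ and back to
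$a_-$, in the plane $z=0$.

Let $(p_j,q_j)$ be the coordinates of the four lines of this loop, and put $p=p_1$.
The first and last lines pass through $a_-$, so $|q_1|\leq C|p|$ and
$|q_4|\leq C|p_4|\leq C|p|$. By (\ref{4.3}) and (\ref{4.4}),
$$
q_4=-q_1+k(p)-k(-ep)+O(p).
$$
If $p\neq0$, one of $k(p)$, $k(-ep)$ is zero and the other is at least
$\sqrt{|p|}$. This is impossible for $p=O(\delta)$. So $p=q_1=0$, and the ray is
$\gamma$ by (iii). \qed

We fix such a $\delta$. The lemma and (ii) imply the following.
\begin{equation}\label{4.6}
\parbox{0.84\textwidth}{Given a ball and a neighborhood of $\gamma$ in phase space,
there is $T$ such that a ray staying in the ball for $|t|\leq T$ lies in that
neighborhood at $t=0$.}
\end{equation}

\subsection{Geometric optics along the periodic ray}

Let $h=1/\lambda$ and $L=-h^2\Delta-1$. Consider a family of Dirichlet solutions of
$Lu=f$, bounded in $L^2$ near $I$, and put $\e=h^{-1}\|f\|+h$. We say that a
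function is $O(\e)$ at a point of phase space if it is $O(\e)$ in $L^2$ after a
fixed microlocal cutoff near that point.

Let $\phi\in L^2(S^1_\theta\times\R^{n-2}_z)$ have semiclassical Fourier transform
supported near $(m,\zeta)=(\pm1,0)$. Define $W^\pm\phi$ by multiplying the Fourier
transform by
$$
\Big(\frac\pi{2h}\Big)^{1/2}H_l^\pm(\varkappa r),\qquad l=|m|/h,\quad
\varkappa=h^{-1}(1-|\zeta|^2)^{1/2},
$$
where $H^+=H^{(1)}$ and $H^-=H^{(2)}$ are the Hankel functions. Then $LW^\pm\phi=0$.
By Debye's expansion [O, Ch.~10], for $r>1.1$ these are superpositions of geometric
optics solutions. The wave front set of $W^+\phi$ lies on the outgoing halves of the
lines in the wave front set of $\phi$, and that of $W^-\phi$ on the incoming halves.
Put $W_j=W^-$ for odd $j$ and $W_j=W^+$ for even $j$.

In the shell $1.2\leq r\leq1.4$ the legs are transversal to the surfaces
$r=\mbox{const}$. Near the $j$-th leg $L$ therefore factors into first order
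evolution operators in $r$, and $W_j$ is an elliptic solution operator for the
relevant factor. By Duhamel's formula there are bounded families $f_j$ with
\begin{equation}\label{4.7}
u=W_jf_j+O(\e)\ \ \mbox{near the $j$-th leg in the shell.}
\end{equation}
By the Wronskian identity for $H_l^\pm$, the flux pairing of $W_jf_j$ and $W_j\phi$
across the shell is $\pm\la f_j,\phi\ra$, with the sign $+$ for even $j$.

For $\phi$ microlocalized near $\sigma_j$ we now construct a Dirichlet solution $v$
that equals $W_j\phi$ on the $j$-th leg and $W_{j+1}T_j^0\phi$ on the next one.

{\it The mirrors.} For $j=2,4$ we add to each geometric optics solution in
$W^+\phi$ its reflection, as in [E, \S3.3]. The reflected phase solves the eikonal
equation and agrees with the incident phase on the mirror. The amplitudes solve the
transport equations and are opposite to the incident ones on the mirror. The
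reflection is transversal, and there is no caustic before the wave has crossed the
shell. So $v$ solves the problem modulo $O(h^\infty)$, $\|v\|\leq C\|\phi\|$, and
$T_j^0$ is a Fourier integral operator of order zero associated with $\kappa_j$.

{\it The cylinder.} For $j=1,3$ we take $v=W^-\phi+W^+S\phi$, where $S=T_j^0$ is the
unitary Fourier multiplier
$$
S_l=-H_l^-(\varkappa)/H_l^+(\varkappa).
$$
Then $v=0$ on $r=1$. Each radial factor of $v$ is a unimodular constant times a real
function $y(r)$ with $y(1)=0$, and Bessel's equation gives
$$
\frac d{dr}\Big((hry')^2+\big((1-|\zeta|^2)r^2-m^2\big)y^2\Big)=2(1-|\zeta|^2)ry^2 .
$$
Integrating from $1$ to $1.4$ we get $\|v\|_{L^2(1<r<1.4)}\leq C\|\phi\|$. By the
Melrose--Sj\"ostrand theorem, $v$ is concentrated on the rays that come in along the
wave front set of $\phi$. In particular $S$ moves wave front sets by $\kappa_j$, and
$S^{-1}$ by $\kappa_j^{-1}$.

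In both cases cut $v$ off in the shell and away from $I$, keeping the part between
the two crossings of the shell. Pair it with $Lu=f$ and use Green's formula. This
gives
$$
\la f_{j+1},T_j^0\phi\ra-\la f_j,\phi\ra=O(\e)\|\phi\| .
$$
The same computation with $v$ in place of $u$ shows that $T_j^0$ is microlocally
unitary. Hence
\begin{equation}\label{4.8}
f_{j+1}=T_j^0f_j+O(\e)\ \ \mbox{near}\ \ \sigma_{j+1}.
\end{equation}

Let $T_j$ be $T_j^0$ composed on the right with a cutoff that has values in $[0,1]$,
has small support, and equals $1$ near $\sigma_j$. For odd $j$ the cutoff is a
function of $(m,\zeta)$ only. Then $\|T_j\|\leq1+O(h)$. Extend $p$ from a
neighborhood of $(\pm1,0)$ to a real function in $C_0^\infty$ with $|p|\leq1/10$, and
put
$$
P=p(hD),\qquad U=e^{-ik(P)},\qquad K=U-1,
$$
$$
Q_1=Q_2=e^{i\theta}-1,\qquad Q_3=Q_4=e^{-i\theta}-1 .
$$
As a function of $p$, $K$ vanishes for $p\geq0$ and has size $\sqrt{|p|}$ for $p<0$.

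Olver's uniform expansions [O, Ch.~11, \S10] give, for $t=l/\varkappa=1+p$,
$$
\frac{(H_l^\pm)'(\varkappa)}{H_l^\pm(\varkappa)}
=\pm i(1-t^2)_+^{1/2}-(t^2-1)_+^{1/2}+O(h^{1/3}).
$$
Since $H_{l+1}=tH_l-H_l'$, we get $S_{l+1}/S_l=e^{ik(p)}+O(h^{1/3})$. Multiplication
by $1+Q_j$ raises $l$ by one. So for odd $j$ the operator $T_j$ commutes with $P$,
and
\begin{equation}\label{4.9}
Q_{j+1}T_j=T_jQ_jU+T_jK+O(h^{1/3}).
\end{equation}
From now on $O(\cdot)$ refers to the operator norm.

For even $j$ we apply Egorov's theorem to (\ref{4.4}) and (\ref{4.5}). Let $A$ stand
for various pseudodifferential operators of order zero. Let $E$ be a self-adjoint
one with symbol $\sqrt e$ near $\sigma_2$ and with $E^2\geq\frac12$. Modulo $O(h)$,
\begin{align}
&PT_2=-T_2E^2P,\qquad T_2P=PT_2A,\label{4.10}\\
&T_2Q_2=Q_3T_2A+T_2PA,\qquad Q_3T_2=T_2Q_2A+T_2PA,\label{4.11}\\
&T_4Q_4=T_4PA+PT_4A,\qquad Q_1T_4=T_4PA+PT_4A.\label{4.12}
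\end{align}

\subsection{The case of many round trips}

Put $\eta=h^{1/3}$ and $\rho_0=h^{5/9}$. Fix a smooth nondecreasing function $Y$
with $Y=0$ on $(-\infty,1]$ and $Y=1$ on $[2,\infty)$, and put $X(p)=1-Y(p)-Y(-p)$.
Write
$$
Y_a^\pm=Y(\pm P/(a\rho_0)),\qquad X_\rho=X(P/\rho).
$$
Only finitely many values of $a>0$ will occur. If $A_1,A_2$ are bounded self-adjoint
operators and $F'(p)=\int e^{isp}d\mu(s)$, then Duhamel's formula gives
\begin{equation}\label{4.13}
\|F(A_1)Z-ZF(A_2)\|\leq\|\mu\|\,\|A_1Z-ZA_2\| .
\end{equation}

The first lemma says that the right mirror exchanges the two halves of the beam.

\begin{lemma}\label{l42}
Modulo $O(\eta)$ we have $T_2Y_a^\pm=Y_{a/8}^\mp T_2Y_a^\pm$ and
$Y_a^\pm T_2=Y_a^\pm T_2Y_{a/8}^\mp$.
\end{lemma}

{\bf Proof.} Take the upper signs. Let $\varphi(p)=\rho_0\varphi_0(p/\rho_0)$, where
$\varphi_0$ is smooth, constant near $-\infty$, at least $a/2$, and equal to its
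argument on $[a,\infty)$. Then $PY_a^+=\varphi(P)Y_a^+$.

Cut off the derivatives of $\varphi(p)$ and $pY(p/(a\rho_0))$ outside $|p|\leq1$.
Their Fourier transforms are then $O(\min(1,|s|^{-1},\rho_0^{-1}s^{-2}))$. By
(\ref{4.13}), $\varphi(P)$ and $PY_a^+$ commute with $E$ up to $O(h\log\frac1h)$. So
(\ref{4.10}) gives
$$
P\,T_2Y_a^+=T_2Y_a^+P'+O(h\log\tfrac1h),\qquad P'=-E\varphi(P)E\leq-a\rho_0/4 .
$$
Apply (\ref{4.13}) with $F(p)=1-Y(-8p/(a\rho_0))$, for which $F(P')=0$. We get
$(1-Y_{a/8}^-)T_2Y_a^+=O(h\rho_0^{-1}\log\frac1h)=O(\eta)$. The other sign is
treated in the same way. For the second identity apply the first one to $T_2^*$,
which satisfies a relation of the same form as (\ref{4.10}). \qed

The second lemma is an uncertainty principle at the left mirror.

\begin{lemma}\label{l43}
$\|X_{\rho_0}T_4X_{\rho_0}\|\leq Ch^{1/18}$.
\end{lemma}

{\bf Proof.} Let $P'$ be a self-adjoint quantization of an extension of
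$p\circ\kappa_4$, and put $X'=X(P'/\rho_0)$. Choose a cutoff $\Psi'$ with
$T_4=T_4\Psi'+O(h^\infty)$, supported where (\ref{4.5}) holds. By (\ref{4.13}),
$X_{\rho_0}T_4=T_4X'+O(h/\rho_0)$ and $[X',\Psi']=O(h/\rho_0)$. So it is enough to
estimate $X'v$ for $v=\Psi'X_{\rho_0}v_0$, $\|v_0\|=1$. Note that
$\|Pv\|\leq C\rho_0$.

Let $F(p)=\int_0^pX(s/\rho_0)^2ds$, so that $|F|\leq2\rho_0$. Since
$[P',[P',P]]=O(h^2)$, expanding Duhamel's formula one step further gives
$$
[P,F(P')]=X'[P,P']X'+O(h^2/\rho_0).
$$
The expectation of the left side in $v$ is $O(\rho_0^2)$. By (\ref{4.5}) and
G\aa rding's inequality, the expectation of the right side has modulus at least
$ch\|X'v\|^2-Ch^2/\rho_0$. Hence
$\|X'v\|^2\leq C(\rho_0^2/h+h/\rho_0)\leq Ch^{1/9}$. \qed

For an operator $B$ on $L^2(S^1\times\R^{n-2})$ define
$$
\tn B=\|B\|+\eta^{-1}\|[e^{i\theta},B]\|+(\eta\rho_0)^{-1}\|[P,B]\| .
$$
This norm is submultiplicative. For pseudodifferential operators of order zero, and
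for $U$, $Y_a^\pm$ and $X_\rho$ with $\rho\geq\rho_0$, we have
$\tn B=\|B\|+O(h^{1/9})$. For functions of $P$ this follows from the fact that
conjugation by $e^{i\theta}$ shifts $m$ by $h$. By the definition and (\ref{4.13}),
\begin{equation}\label{4.14}
\|[Z,B]\|\leq C\eta\tn B\quad\mbox{for}\quad Z=P,\ Q_j,\ Y_a^\pm,
\end{equation}
and so also for products of two such operators $Z$.

For $\rho\geq\rho_0$ put $T_j^\rho=T_jX_\rho$ if $j$ is odd and $T_j^\rho=T_j$ if $j$
is even. These operators satisfy (\ref{4.9})--(\ref{4.12}) uniformly in $\rho$. A
{\it word} of $N$ round trips is a product
$$
B_{4N+1}T_{4N}^\rho B_{4N}\cdots T_2^\rho B_2T_1^\rho B_1,\qquad\tn{B_j}\leq1 .
$$
Let $\omega(\rho,N)$ be the supremum of the norms of such words. We always have
$N=O(\log\log\frac1h)$, so $O(N)$ factors of size $1+O(h^{1/9})$ multiply to at most
$2$. In particular we may assume that $\|T_j^\rho\|\leq1$.

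\begin{pro}\label{p41}
There are constants $\rho_1>0$ and $C_1$ such that $\omega(\rho_1,N)\to0$ as
$h\to0$, where $N=\lceil C_1\log\log\frac1h\rceil$.
\end{pro}

{\bf Proof.} Fix $\rho$ and $N$, and drop the superscript $\rho$. Let $[Z]_j$ be the
supremum of the norms of the words in which $T_j$ is replaced by $Z$. This is a
seminorm, $[Z]_j\leq\|Z\|$, and $[BZB']_j\leq\tn B\,\tn{B'}\,[Z]_j$. Put
$\la Z\ra_j=[T_jZ]_j$. For $Z$ as in (\ref{4.14}), moving $Z$ past $B_{j+1}$ gives
\begin{equation}\label{4.15}
[ZT_j]_j=\la Z\ra_{j+1}+O(\eta).
\end{equation}

Let $\alpha_i$ be the largest of the four numbers $\la P\ra_j$ in the $i$-th round
trip. Because of the factors $X_\rho$, $\alpha_i\leq C(\rho+\eta)$. Fix $i$ with
$1<i<N$, number the factors of this round trip by $1,2,3,4$, and put
$$
\beta=\max(\alpha_{i-1},\alpha_i,\alpha_{i+1})+\eta .
$$
We claim that
\begin{equation}\label{4.16}
\alpha_i\leq C\sqrt\rho\,\beta+C\eta,\qquad
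\la1-X_{\rho_0}\ra_j\leq C\rho_0^{-1/2}\beta\quad(1\leq j\leq4).
\end{equation}
The proof has five steps, in which (\ref{4.14}) and (\ref{4.15}) are used freely.

1) By (\ref{4.12}), $\la Q_1\ra_1+\la Q_4\ra_4\leq C\beta$.

2) We have $KY_a^+=0$ and $UY_a^+=Y_a^+$. So (\ref{4.9}) gives
$Q_2Y_a^+T_1=T_1Q_1Y_a^+$ and $T_3Q_3Y_a^+=Q_4T_3Y_a^+$ modulo $O(\eta)$. By step 1,
$$
\la Q_2Y_a^+\ra_2+\la Q_3Y_a^+\ra_3\leq C\beta .
$$

3) By (\ref{4.11}) and Lemma \ref{l42}, modulo $O(\eta)$,
\begin{align*}
T_2Q_2Y_a^-&=Q_3Y_{a/8}^+T_2Y_a^-A+T_2PAY_a^-,\\
Q_3Y_a^-T_2&=Y_a^-T_2Q_2Y_{a/8}^+A+Y_a^-T_2PA .
\end{align*}
By step 2, $\la Q_2Y_a^-\ra_2+\la Q_3Y_a^-\ra_3\leq C\beta$.

4) For $j=1,3$, (\ref{4.9}) gives
$T_jKY_a^-=Q_{j+1}Y_a^-T_j-T_jQ_jY_a^-U+O(\eta)$. By steps 1 and 3,
$\la KY_a^-\ra_j\leq C\beta$. Now
$$
T_jPY_a^-=T_jKY_{a/2}^-F_1(P),\qquad T_jY_a^-=T_jKY_{a/2}^-F_2(P),
$$
where $F_1(P)=PY_a^-X_{2\rho}/K$ and $F_2(P)=Y_a^-/K$. The functions $F_1,F_2$ are
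bounded by $C\sqrt\rho$ and $C\rho_0^{-1/2}$, and their derivatives by
$C\rho_0^{-1/2}$ and $C\rho_0^{-3/2}$. So $\tn{F_1(P)}\leq C\sqrt\rho$ and
$\tn{F_2(P)}\leq C\rho_0^{-1/2}$. Hence
\begin{equation}\label{4.17}
\la PY_a^-\ra_j\leq C\sqrt\rho\,\beta+C\eta,\qquad
\la Y_a^-\ra_j\leq C\rho_0^{-1/2}\beta .
\end{equation}
Since $T_1,T_3$ commute with $P$, this holds for $j=2,4$ as well.

5) By Lemma \ref{l42} and (\ref{4.10}), modulo $O(\eta)$,
$$
T_2PY_1^+=PY_{1/8}^-T_2AY_1^+,\qquad PY_1^+T_2=Y_1^+T_2PY_{1/8}^-A .
$$
Together with Lemma \ref{l42} itself, this transfers (\ref{4.17}) to $Y_1^+$ for
$j=2,3$, and then for $j=1,4$. Finally $1=Y_1^++Y_1^-+X_{\rho_0}$ and
$\|PX_{\rho_0}\|\leq2\rho_0\leq\eta$. This proves (\ref{4.16}).

Fix $\rho_1$ so small that $C\sqrt{\rho_1}\leq\frac12$ in (\ref{4.16}). Iterating
(\ref{4.16}) we get, for $\rho_0\leq\rho\leq\rho_1$,
\begin{equation}\label{4.18}
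\alpha_i\leq C'\big((C\sqrt\rho)^\ell\rho+\eta\big)\quad\mbox{if}\quad\ell<i\leq N-\ell .
\end{equation}

Let $\rho_0\leq\rho'\leq\rho/2$. For odd $j$ we have
$T_j^\rho-T_j^{\rho'}=T_j^\rho(1-X_{\rho'})$, and $1-X_{\rho'}=PF(P)$ with
$\tn{F(P)}\leq C/\rho'$. Replace $T_j^\rho$ by $T_j^{\rho'}$, one factor at a time,
in the round trips $\ell<i\leq N-\ell$. The cutoffs already inserted are absorbed in
the $B_j$. Then (\ref{4.18}) gives
\begin{equation}\label{4.19}
\omega(\rho,N)\leq\omega(\rho',N-2\ell)
+C'N\,\frac{(C\sqrt\rho)^\ell\rho+\eta}{\rho'} .
\end{equation}

First use (\ref{4.19}) with $\rho=\rho_1$, $\rho'=\rho_2=1/\log\frac1h$ and
$\ell=\lceil3\log\log\frac1h\rceil$. The error term tends to zero. Then use it
repeatedly with $\ell=1$ and $\rho_{s+1}=\rho_s^{5/4}$, and stop at the first value
$\rho_*\leq h^{1/4}$. This takes $O(\log\log\frac1h)$ steps, and
$\rho_*\geq h^{5/16}$. The sum of the errors is at most
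$C(N\rho_2^{1/4}+N^2h^{1/48})$, which tends to zero. So if $C_1$ is large,
$$
\omega(\rho_1,N)\leq\omega(\rho_*,6)+o(1).
$$

In a word of six round trips with $\rho=\rho_*$, (\ref{4.18}) gives
$\alpha_i\leq C\eta$ for $2\leq i\leq5$. Write the last factor of the third round
trip as
$$
T_4=T_4(1-X_{\rho_0})+(1-X_{\rho_0})T_4X_{\rho_0}+X_{\rho_0}T_4X_{\rho_0}.
$$
By (\ref{4.16}) the first two terms contribute
$O(\rho_0^{-1/2}\eta)=O(h^{1/18})$. By Lemma \ref{l43} so does the third. \qed

\subsection{The resolvent estimate}

Let $\cB$ be an open ball containing $\cO$ and $\supp\chi$. Let $u$ be an outgoing
solution of $Lu=f$, with $f$ supported in $\supp\chi$ and
$\|u\|_{L^2(\Omega\cap\cB)}=1$. The upper bound in (\ref{1.4}) amounts to
\begin{equation}\label{4.20}
\|f\|\geq ch/\log\log\tfrac1h .
\end{equation}
We may assume that $\|f\|\leq h$. As before, $\e=h^{-1}\|f\|+h$.

\begin{lemma}\label{l44}
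(a) The function $u$ is $O(\e)$ at each interior point over $\cB$ through which
there passes no ray bounded for $t\leq0$.

(b) If $A$ is a microlocal cutoff equal to $1$ near an interior point of $\gamma$,
then $1\leq C(\|Au\|+\e)$.
\end{lemma}

{\bf Proof.} Outside $\cB$ the function $u$ is given by the free outgoing resolvent
applied to a function supported in $\cB$. So $u$ is bounded in $L^2_{loc}$, and its
wave front set outside $\overline\cB$ lies on rays leaving $\cB$. Let
$\chi_1\in C_0^\infty$ equal $1$ near $\overline\cB$. Then $g=[L,\chi_1]u$ is $O(h)$
and is concentrated on these rays.

Take $\varphi\in C_0^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put
$w=\varphi(L)\chi_1u=\chi_1u+O(h)$. Let $V(t)=\exp(-it(\sqrt{-\Delta}-\lambda))$. We
have $(\sqrt{-\Delta}-\lambda)w=h^{-1}\varphi_1(L)(f+g)$ with
$\varphi_1\in C_0^\infty$. So for each fixed $t$,
\begin{equation}\label{4.21}
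w=V(t)w+O(\e)+g_t,
\end{equation}
where $g_t$ is concentrated on rays that never return to $\cB$.

In case (a), by (ii) there is $t$ such that all rays ending near the given point
were outside $\supp\chi_1$ a time $t$ earlier. Now (\ref{4.21}) and the
Melrose--Sj\"ostrand theorem prove (a).

For (b), choose $\tau>0$ such that $A=1$ near an arc of $\gamma$ of length $2\tau$.
Iterating (\ref{4.21}) $J$ times we get, in $L^2(\Omega\cap\cB)$,
$$
w=\big(V(\tau)(1-A)\big)^Jw+O(\|Au\|+\e).
$$
Consider a ray of length $J\tau$ from $\supp\chi_1$ to $\overline\cB$. If $J$ is
large, then by (\ref{4.6}) it follows $\gamma$ closely for a full period. So at some
multiple of $\tau$ it lies in the interior of the set where $A=1$. By the
Melrose--Sj\"ostrand theorem the first term is $O(h^\infty)$ in $\Omega\cap\cB$.
\qed

\smallskip
{\bf Proof of Theorem \ref{th2}.} The ray $\gamma$ is of both kinds (a) and (b), so
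the lower bound follows from Theorem \ref{th1}. It remains to prove (\ref{4.20}). Put
$$
M=T_4T_3^{\rho_1}T_2T_1^{\rho_1},\qquad\kappa=\kappa_4\kappa_3\kappa_2\kappa_1 .
$$
The operator $M$ moves wave front sets by $\kappa$. Let $\mathcal V$ be a
neighborhood of $\sigma_1$ so small that, along the round trips starting in
$\mathcal V$, (\ref{4.8}) holds and all cutoffs in $M$ equal $1$.

Let $\Gamma$ be the set of lines near $\sigma_1$ that can be continued to a ray
bounded for $t\leq0$. It is closed by (ii), and locally invariant under $\kappa$ by
(iii). By Lemma \ref{l44}(a) and (\ref{4.7}), $f_1$ is $O(\e)$ at the points near
$\sigma_1$ that are not in $\Gamma$.

If $\sigma\in\Gamma$ is close to $\sigma_1$, its ray stays in $\cB$ during the whole
past and for a long time in the future. Hence (\ref{4.6}) provides
$\psi\in C_0^\infty(\mathcal V)$, with $0\leq\psi\leq1$ and $\psi=1$ near
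$\sigma_1$, and an integer $\ell$ with the following property. For
$\sigma\in\Gamma\cap\supp\psi$ all the points $\kappa^{-i}\sigma$, $i\geq0$, lie in
$\mathcal V$, and $\psi=1$ near $\kappa^{-\ell}\sigma$.

Put $\Psi=\Op(\psi)$. Then
\begin{equation}\label{4.22}
\Psi f_1=\Psi M^\ell\,\Psi f_1+O(\e).
\end{equation}
Indeed, at a point of $\Gamma\cap\supp\psi$ the difference $f_1-M^\ell\Psi f_1$ is
$O(\e)$ by (\ref{4.8}). At the other points of $\supp\psi$ each of its two terms is
$O(\e)$, because $\Gamma$ is invariant.

Iterate (\ref{4.22}) $N$ times, with $N$ as in Proposition \ref{p41}. We have
$\tn\Psi\leq1+O(h^{1/9})$. So all the powers $(\Psi M^\ell)^i$ with $i\leq N$ have
norm at most $2$, and the $N$-th power has norm at most $\frac12$ for small $h$.
Therefore $\|\Psi f_1\|\leq CN\e$.

By (\ref{4.7}), $\|Au\|\leq CN\e$ for a cutoff $A$ with small support around a point
of the first leg. Lemma \ref{l44}(b) now gives $1\leq CN(h^{-1}\|f\|+h)$, which is
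(\ref{4.20}). \qed

\smallskip
{\bf Remark 4.1.} The obstacle of Theorem \ref{th2} is also trapping in the sense of
ordinary reflected rays. The flow is continuous near $\gamma$, so for every $T$ an
open set of rays stays near $\cO$ for the time $T$. By (\ref{1.3}), the local
smoothing estimate for (\ref{1.1}) holds outside this obstacle with the factor
$\log\log\lambda$. By \S3 this factor cannot be improved.

\smallskip
{\bf Remark 4.2.} The lower bound was proved for all tame rays. We have not proved it
for obstacles all of whose trapped rays fail to be tame. A ray can fail to be tame
through tangencies of infinite order, or by approaching a gliding arc through more
and more frequent reflections. The construction in \S4.1 uses the variable $x_n$ to
remove all other trapped rays, and we do not know whether Theorem \ref{th2} holds
for $n=2$.

\begin{thebibliography}{CSGS}

\bibitem[BW]{BW} D. Baskin, J. Wunsch, Resolvent estimates and local decay of waves
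on conic manifolds, J. Differential Geom. 95 (2013).

\bibitem[BBR]{BBR} J.-F. Bony, N. Burq, T. Ramond, Minoration de la r\'esolvante
dans le cas captif, C. R. Math. Acad. Sci. Paris 348 (2010).

\bibitem[Br]{Br} Y. Brenier, Convergence of the Vlasov-Poisson system to the
incompressible Euler equations, Comm. PDE 25 (2000).

\bibitem[B1]{B1} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des
ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du
r\'eel, Acta Math. 180 (1998).

\bibitem[B2]{B2} N. Burq, Smoothing effect for Schr\"odinger boundary value
problems, Duke Math. J. 123 (2004).

\bibitem[CSGS]{CSGS} S. N. Chandler-Wilde, E. A. Spence, A. Gibbs, V. P.
Smyshlyaev, High-frequency bounds for the Helmholtz equation under parabolic
trapping and applications in numerical analysis, arXiv:1708.08415.

\bibitem[E]{E} G. Eskin, A simple proof of magnetic and electric Aharonov-Bohm
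effects, arXiv, July 2014.

\bibitem[H]{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators
III, Springer, 1985.

\bibitem[I]{I} M. Ikawa, Decay of solutions of the wave equation in the exterior of
several convex bodies, Ann. Inst. Fourier 38 (1988).

\bibitem[K]{K} T. Kato, Wave operators and similarity for some non-selfadjoint
operators, Math. Ann. 162 (1966).

\bibitem[Le]{Le} G. Lebeau, \'Equation des ondes amorties, in: Algebraic and
Geometric Methods in Mathematical Physics, Kluwer, 1996.

\bibitem[LZ]{LZ} F. Lin, P. Zhang, Semiclassical limit of the Gross-Pitaevskii
equation in an exterior domain, Arch. Ration. Mech. Anal. 179 (2006).

\bibitem[MS]{MS} R. Melrose, J. Sj\"ostrand, Singularities of boundary value
problems I, II, Comm. Pure Appl. Math. 31 (1978) and 35 (1982).

\bibitem[NSZ]{NSZ} S. Nonnenmacher, J. Sj\"ostrand, M. Zworski, Fractal Weyl law for
open quantum chaotic maps, Ann. of Math. 179 (2014).

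\bibitem[O]{O} F. W. J. Olver, Asymptotics and Special Functions, Academic Press,
1974.

\bibitem[R]{R} J. Ralston, Solutions of the wave equation with localized energy,
Comm. Pure Appl. Math. 22 (1969).

\bibitem[Sc]{Sc} M. Schatzman, Uniqueness and continuous dependence on data for
one-dimensional impact problems, Math. Comput. Modelling 28 (1998).

\bibitem[V]{V} L. Vacossin, Resolvent estimates in strips for obstacle scattering in
2D and local energy decay for the wave equation, arXiv:2211.17003.

\bibitem[Va]{Va} B. R. Vainberg, Asymptotic Methods in Equations of Mathematical
Physics, Gordon and Breach, 1989.

\bibitem[Z]{Z} M. Zworski, Semiclassical Analysis, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
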